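\documentclass{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\newtheorem{innercustom}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustom{#1}\innercustom}{\endinnercustom}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\aH}{\mathcal{H}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\Ric}{\mathsf{Ric}}
\newcommand{\Lip}{\mathsf{Lip}}
\newcommand{\lip}{\mathsf{lip}}
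\newcommand{\heat}{\mathsf{h}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\title{Min-max minimal hypersurfaces in spaces with lower Ricci bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every non-collapsed $\RCD(K,N)$ space with $K>0$ and $N\geq 3$ contains a closed minimal hypersurface. It bounds an open set, its area is the min-max width of the space, and it minimizes the perimeter in all balls of a radius depending only on $K$, $N$ and the volume. The statement is false for $N=2$. For $K$ of any sign, we construct closed hypersurfaces of constant mean curvature $H$ in compact non-collapsed spaces whenever $N\geq3$ and $K+H^2/(N-1)>0$. We also show that the widths, and subsequences of the hypersurfaces, converge along Gromov--Hausdorff converging sequences. The construction combines the heat flow with needle decompositions, and it needs no regularity theory for stable hypersurfaces.
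\end{abstract}

\tableofcontents

\section*{Introduction}

How much of the theory of minimal hypersurfaces survives in a singular ambient space with a lower curvature bound? This question, raised for instance by Gromov \cite{Gro}, is well understood for \emph{minimizers}. Mondino and Semola \cite{MS} proved Laplacian comparison and partial regularity for locally perimeter minimizing sets in non-collapsed $\RCD(K,N)$ spaces (see also Ding \cite{Ding} for limits of smooth minimizers). Cucinotta \cite{Cu} showed that the heat flow approximates the area functional, and deduced that Sobolev area minimizers on a limit space are limits of area minimizers.

Minimization, however, does not in general produce a \emph{closed} minimal hypersurface. When $K>0$, a minimal boundary loses area as soon as it is pushed to one side. On a smooth manifold one uses instead the min-max theory of Almgren and Pitts \cite{Pitts}, or its Allen--Cahn version \cite{Gua}. Both rest on varifolds, on the monotonicity formula and on the regularity theory for stable hypersurfaces \cite{SS,Wic}. These tools are not available on $\RCD$ spaces, and to our knowledge the existence problem was open even for Alexandrov spaces and Ricci limits. Here we solve it for non-collapsed spaces of positive Ricci curvature.

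Let $(\X,\sd,\m)$ be a compact metric measure space and let $\sP(E)$ be the perimeter of $E\subset\X$. A \emph{path} is a family of Borel sets $(F_s)_{s\in[a,b]}$ such that $s\mapsto 1_{F_s}$ is continuous in $\sL^1(\X)$. A \emph{sweepout} is a path from $\emptyset$ to $\X$. For $H\geq0$ we set
\[
\cF(E):=\sP(E)-H\m(E),\qquad W_H(\X):=\inf_{\text{sweepouts}}\ \sup_s\,\cF(F_s).
\]
The number $W_0(\X)$ is the one-parameter min-max \emph{width} of $\X$.

\begin{customthm}{1}\label{T1}
Let $(\X,\sd,\aH^N)$ be an $\RCD(K,N)$ space with $K>0$, $N\geq3$ and $\aH^N(\X)\geq v>0$. Then there is an open set $E\subset\X$ with
\[
\sP(E)=W_0(\X)>0
\]
which is perimeter minimizing in every ball of radius $\rho=\rho(K,N,v)>0$. If $\X$ has no boundary, then $\partial E$ is a topological $(N-1)$-manifold outside a closed set of Hausdorff dimension at most $N-3$.
\end{customthm}

The last assertion follows from the first one and \cite{MS}. The theorem applies to all Alexandrov spaces of curvature at least $1$ and dimension at least $3$, whose singular set may be dense. The restriction on the dimension is necessary, see Example \ref{E:dim2}. This reflects a classical fact: convex surfaces contain closed quasigeodesics \cite{Pog}, but a typical convex surface contains no closed geodesic \cite{Gru}.

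Theorem \ref{T1} is a special case of a result which allows any $K\in\R$ and more general measures. Given $N\in(1,\infty)$ and $D,V>0$, let $\cM=\cM(K,N,D,V)$ be the class of $\RCD(K,N)$ spaces with diameter at most $D$, with $\m(\X)=1$, and with
\begin{equation}\label{E:vol}
\m(B_r(x))\leq Vr^3\qquad\text{for all }x\in\X,\ r>0.
\end{equation}
After normalizing the measure, every compact non-collapsed space of dimension at least $3$ lies in such a class. We assume that
\begin{equation}\label{E:curv}
H\geq 0\qquad\text{and}\qquad K+\frac{H^2}{N-1}>0 .
\end{equation}

\begin{customthm}{2}\label{T2}
Assume \eqref{E:curv}. There is $\rho=\rho(K,N,D,V,H)>0$ such that every $\X\in\cM$ contains an open set $E$ with the following properties.
\begin{enumerate}
\item[(i)] $\cF(E)=W_H(\X)>0$.
\item[(ii)] $\cF(E)\leq\cF(F)$ whenever $E\Delta F\subset\subset B_\rho(x)$ for some $x\in\X$.
\item[(iii)] $\sP(E,B_r(x))\geq \m(B_{r/3}(x))/(4r)$ for all $x\in\partial E$ and $0<r\leq\rho$.
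\end{enumerate}
\end{customthm}

Property (ii) is the variational way of saying that $\partial E$ has constant mean curvature $H$. Our third result is a min-max counterpart of the convergence theorems in \cite{Cu}. A related continuity result, for nonlinear eigenvalues, is proved in \cite{AHP}.

\begin{customthm}{3}\label{T3}
Assume \eqref{E:curv}, and let $\X_i\in\cM$ converge to $\X$ in the measured Gromov--Hausdorff sense. Then $W_H(\X_i)\to W_H(\X)$. Along a subsequence, the sets $E_i\subset\X_i$ constructed in Theorem \ref{T2} converge in $\sL^1$ to an open set $E\subset\X$ satisfying (i)--(iii), the perimeter measures converge weakly, and $\partial E_i\to\partial E$ in the Hausdorff sense.
\end{customthm}

The closest earlier results concern smooth manifolds with positive Ricci curvature. There, Zhou \cite{Zhou} used equidistant sets to build optimal sweepouts. Multiplicity one was proved by Ketover--Marques--Neves \cite{KMN}, Ram\'irez-Luna \cite{RL} and Bellettini \cite{Bel}. Min-max hypersurfaces of constant mean curvature \cite{ZZ,BWi} may touch themselves in general, and Bellettini--Workman \cite{BWo} showed that those of \cite{BWi} do not when $\Ric>0$. Following Chodosh--Liokumovich--Spolaor \cite{CLS}, Bellettini and Marshall-Stevens \cite{BMS} proved that these hypersurfaces are locally minimizing near isolated singularities. From \cite{KMN,Bel,BMS} we take the idea that instability can pay for a local modification of the hypersurface. All these works start from a hypersurface already known to be regular. We show that the idea can be run with no prior regularity, and that it then \emph{yields} the regularity. Thus Theorem \ref{T2} gives new information on manifolds too: it needs no sign on the Ricci curvature, and $\rho$ does not depend on sectional curvature or injectivity radius.

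The proof has two parts. In Section \ref{S:pairs} we replace sets by $1$-Lipschitz functions $z$, and the perimeter by the integral of a narrow Gaussian function of $z$. The heat flow turns a sweepout into a path of such functions with asymptotically no loss, thanks to the sharp inequality of Bakry and Ledoux \cite{BL}. This plays the role of Dey's comparison of the Almgren--Pitts and Allen--Cahn widths \cite{Dey}. The main observation is that \emph{a critical point of the new functional is a Kantorovich potential}. The needle decomposition of Klartag \cite{Kla} and Cavalletti--Mondino \cite{CM} then reduces its Euler--Lagrange equation to one dimension. In the limit we obtain a signed distance function with Laplacian bounds. In Section \ref{S:min} we use its gradient, in the manner of a calibration, to estimate the area of deformations. This replaces the second variation formula. Theorem \ref{T3} is proved in Section \ref{S:conv}, and the Appendix contains applications and the two-dimensional example.

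Our argument uses the strict inequality in \eqref{E:curv}. It does not settle the existence of closed minimal hypersurfaces when $K\leq0$.

\section{Preliminaries}

We fix $K,N,D,V,H$ satisfying \eqref{E:curv}. The letters $C,c$ denote positive constants which depend only on these five numbers and may change from line to line. We also fix $\kappa>0$ so small that
\begin{equation}\label{E:kappa}
K+\frac{y^2}{N-1}\geq\kappa\qquad\text{whenever } |y-H|\leq\kappa D .
\end{equation}
Unless stated otherwise, $(\X,\sd,\m)\in\cM$, the measure has full support, and $W:=W_H(\X)$. Balls are open, and $A\subset\subset U$ means that $\bar A\subset U$. We write $t^\pm:=\max\{\pm t,0\}$.

\subsection{Properties of \texorpdfstring{$\RCD$}{RCD} spaces}

The space $\X$ is compact and geodesic, and it satisfies the Bishop--Gromov and Poincar\'e inequalities \cite{Sturm,Raj}. Hence, for $f\in\Lip(\X)$, the relaxed gradient $|\nabla f|$ equals the local Lipschitz constant $\lip(f)$ almost everywhere \cite{Ch}. The space $\mathsf W^{1,2}(\X)$ is Hilbert, and the product $\nabla f\cdot\nabla g$ obeys the usual locality, chain and Leibniz rules. A Sobolev function with $|\nabla f|\leq1$ has a $1$-Lipschitz representative \cite{AGS}.

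Let $\heat_t$ be the heat flow, which preserves mass and pointwise bounds and is a contraction in $\sL^2(\X)$. Let $\Phi$ be the standard Gaussian distribution function and let $I:=\Phi'\circ\Phi^{-1}$. Then $I(0)=I(1)=0$ and $II''=-1$ on $(0,1)$. The following estimates are \cite[Corollary 3.5]{Sav} and \cite[Proposition 3.1]{DPM}. The second one goes back to \cite{BL} in the smooth case.

\begin{proposition}\label{P:heat}
Let $t>0$ and $k(t):=2\int_0^te^{2Ks}\,ds$. If $f\in\mathsf W^{1,2}(\X)$, then $|\nabla\heat_tf|\leq e^{-Kt}\heat_t|\nabla f|$. If $f:\X\to[0,1]$ is Borel, then $|\nabla\heat_tf|\leq k(t)^{-1/2}I(\heat_tf)$.
\end{proposition}

A \emph{$\mathsf{CD}(K,N)$ density} on a bounded open interval $J$ is a locally Lipschitz function $h:J\to(0,\infty)$ such that
\begin{equation}\label{E:CD}
(\log h)''+\frac{((\log h)')^2}{N-1}\leq-K
\end{equation}
in the sense of distributions. We extend such functions by zero to $\R$. The next statement is the localization theorem \cite[Theorem 5.1]{CM}. Its proof starts from an arbitrary Kantorovich potential $z$, and the curves $\sigma_q$ are the transport rays of $z$.

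\begin{thm}\label{T:needles}
Let $f\in\sL^\infty(\X)$ be nonzero with $\int f\,d\m=0$, and let $z$ maximize $\int fw\,d\m$ among $1$-Lipschitz functions $w$. Then there are a Borel set $\mathcal T$, outside which $f=0$ a.e., and a probability space $(Q,\mathfrak q)$ with the following properties. For a.e.\ $q\in Q$ there are an open interval $J_q$, an isometric embedding $\sigma_q:J_q\to\X$ with $z(\sigma_q(t))=t$, and a $\mathsf{CD}(K,N)$ density $h_q$ on $J_q$, such that
\[
\int_{J_q}(f\circ\sigma_q)\,h_q\,dt=0 .
\]
Moreover, $\int_{\mathcal T}g\,d\m=\int_Q\int_{J_q}(g\circ\sigma_q)\,h_q\,dt\,d\mathfrak q$ for every bounded Borel function $g$.
\end{thm}

In this situation, every $\psi\in\Lip(\X)$ satisfies
\begin{equation}\label{E:der}
(\psi\circ\sigma_q)'(t)=(\nabla\psi\cdot\nabla z)(\sigma_q(t))\qquad\text{for a.e.\ $q$ and a.e.\ }t\in J_q .
\end{equation}
Indeed, at almost every such point and for all rational $a$,
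\[
|1+a(\psi\circ\sigma_q)'|^2\leq\lip(z+a\psi)^2\leq 1+2a\,\nabla\psi\cdot\nabla z+a^2|\nabla\psi|^2 ,
\]
and it suffices to let $a\to0$ from both sides.

\subsection{Sets of finite perimeter and sweepouts}

For $U$ open, $\sP(E,U)$ is the infimum of $\liminf\int_U\lip(f_n)\,d\m$ over locally Lipschitz functions $f_n\to1_E$ in $\sL^1(U)$. If $\sP(E):=\sP(E,\X)$ is finite, then $\sP(E,\cdot)$ extends to a Borel measure. We use freely its locality, its invariance under complements, its subadditivity under unions and intersections, the coarea formula, and compactness and lower semicontinuity in $\sL^1$, see \cite{Mir}.

Let $\cF_E$ be the signed measure $\sP(E,\cdot)-H1_E\m$. Given sets $E,F$ of finite perimeter and a Lipschitz function $\chi:\X\to[0,1]$, put $u:=(1-\chi)1_E+\chi1_F$. The Leibniz rule, applied to optimal approximations of $1_E$ and $1_F$, and the coarea formula give
\begin{equation}\label{E:cut}
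\int_0^1\cF(\{u>s\})\,ds\leq\cF(E)+\int\chi\,d(\cF_F-\cF_E)+\int_{E\Delta F}|\nabla\chi|\,d\m .
\end{equation}

The class $\cM$ is closed under measured Gromov--Hausdorff (mGH) convergence. We realize a convergence $\X_i\to\X$ inside a compact metric space $Z$, and we say that $E_i\to E$ in $\sL^1$ if $1_{E_i}\m_i\rightharpoonup1_E\m$ in $Z$. The following facts are proved in \cite[Section 3]{ABS}.

\begin{proposition}\label{P:ABS}
Let $\X_i\in\cM$ converge to $\X$ in the mGH sense.
\begin{enumerate}
\item If $\sup_i\sP(E_i)<\infty$, then a subsequence converges in $\sL^1$ to a set $E$. Along it, $\sP(E,U)\leq\liminf\sP(E_i,U)$ for every open $U\subset Z$.
\item If $F\subset\X$ has finite perimeter, then along a subsequence there are $F_i\to F$ in $\sL^1$ with $\sP(F_i,\cdot)\rightharpoonup\sP(F,\cdot)$.
\item If $E_i\to E$ and $F_i\to F$ in $\sL^1$, then $E_i\Delta F_i\to E\Delta F$ in $\sL^1$.
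\end{enumerate}
\end{proposition}

\begin{lemma}\label{L:basic}
The following hold.
\begin{enumerate}
\item The balls $B_r(x)$ depend continuously on $r\geq0$ in $\sL^1$, and $\sP(B_r(x))\leq Cr^2$.
\item If $E\Delta F\subset B_r(x)$ with $r\leq1$, then $E$ and $F$ are joined by a path along which $\cF\leq\max\{\cF(E),\cF(F)\}+Cr^2$.
\item $c\leq W\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Bishop--Gromov inequality, $r\mapsto\m(B_r(x))$ is continuous and its upper right derivative is at most $C\m(B_r(x))/r$. This derivative bounds the perimeter, so the first assertion follows from \eqref{E:vol}. For the second, follow $E\cup B_s(x)$ as $s$ increases from $0$ to $r$, and then $F\cup B_s(x)$ as $s$ decreases to $0$.

Concentric balls form a sweepout, so $W\leq C$. For the lower bound, let $r\leq1$ and suppose that $\m(E)=v_r:=\frac12\inf_x\m(B_r(x))$. The Poincar\'e inequality gives $\m(E\cap B_r(x))\leq Cr\,\sP(E,B_{2r}(x))$ for all $x$. Summing over a maximal $r$-separated set, we get $\m(E)\leq Cr\,\sP(E)$. Fix $r$ with $Cr(H+1)\leq1$. Then $\cF(E)\geq v_r\geq c$, and every sweepout contains a set of measure $v_r$.
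\end{proof}

\section{Heat flow approximation of the width and critical pairs}\label{S:pairs}

This section constructs the following object, which takes the place of the min-max varifold.

\begin{definition}\label{D:pair}
A \emph{critical pair} $(z,\mu)$ consists of a $1$-Lipschitz function $z$ with $\Sigma:=\{z=0\}\neq\emptyset$ and of a finite non-negative measure $\mu$ concentrated on $\Sigma$, such that:
\begin{enumerate}
\item[(a)] $|z|=\sd(\cdot,\Sigma)$, and $\m(\{a<z<b\})\leq e^{HD}(W+H)(b-a)$ for all $a<b$;
\item[(b)] for both choices of sign and every non-negative $\psi\in\Lip(\X)$,
\[
-\int\nabla\psi\cdot\nabla z^\pm\,d\m\leq\int\psi\,d\mu+\int_{\{z^\pm>0\}}(\pm H-\kappa z^\pm)\,\psi\,d\m ;
\]
\item[(c)] $\mu(\X)-H\m(\{z<0\})\leq W$.
\end{enumerate}
\end{definition}

For small $\eps>0$ we define
\[
\gamma_\eps(t):=\frac1\eps\,\Phi'\Big(\frac t\eps+H\eps\Big),\qquad
\Psi_\eps(t):=\gamma_\eps(t)-H\int_t^\infty\gamma_\eps\,ds,\qquad
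\cG_\eps(z):=\int\Psi_\eps(z)\,d\m .
\]
Thus $\gamma_\eps$ is a Gaussian probability density concentrating at $0$. We have $\Psi_\eps\geq\gamma_\eps-H$ and
\begin{equation}\label{E:gauss}
\gamma_\eps'(t)=-(\eps^{-2}t+H)\gamma_\eps(t),\qquad \Psi_\eps'(t)=-\eps^{-2}\,t\,\gamma_\eps(t).
\end{equation}
Let $\cL$ be the set of $1$-Lipschitz functions $z$ on $\X$ with $|z|\leq D+1$. It is convex and compact in the uniform topology, which on $\cL$ agrees with the topology of $\sL^2(\X)$. We write $o(1)$ for quantities which tend to zero with $\eps$ and depend only on $\eps$ and on our fixed constants.

\begin{proposition}\label{P:approx}
For small $\eps$ there is a map $F\mapsto z_F$ from Borel sets to $\cL$, continuous with respect to $\sL^1$ convergence, such that $z_\emptyset\equiv D+1$, $z_\X\equiv-D-1$ and
\[
\cG_\eps(z_F)\leq(1+o(1))\,\sP(F)-H\m(F)+o(1).
\]
\end{proposition}

\begin{proof}
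Choose $\tau=o(1)$ with $k(\tau)=\eps^2$. Set $u:=\heat_\tau1_F$ and
\[
\tilde z:=-\eps\,\Phi^{-1}(u)-H\eps^2\in[-\infty,+\infty],
\]
and let $z_F$ be the truncation of $\tilde z$ at the levels $\pm(D+1)$. Then $z_F$ is a fixed Lipschitz function of $u$, so it depends continuously on $F$. Since $(\Phi^{-1})'=1/I$, Proposition \ref{P:heat} gives $|\nabla z_F|\leq1$, hence $z_F\in\cL$. We have $\Psi_\eps(\tilde z)=I(u)/\eps-Hu$, and the truncation changes this quantity by at most $\int_{|t|>D+1}|\Psi_\eps'|\,dt=o(1)$. It remains to show that
\begin{equation}\label{E:bobkov}
\int I(u)\,d\m\leq\eps\,e^{-K\tau}\,\sP(F).
\end{equation}
This is an integrated form of Bobkov's inequality, and we follow the semigroup argument of \cite{BL}. Let $u_t:=\delta+(1-2\delta)\heat_t1_F$ with $0<\delta<1/2$. Applying the first estimate of Proposition \ref{P:heat} to Lipschitz approximations of $1_F$, we get $\int|\nabla u_t|\,d\m\leq e^{-Kt}\sP(F)$. By the second estimate,
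\[
\frac d{dt}\int I(u_t)\,d\m=\int\frac{|\nabla u_t|^2}{I(u_t)}\,d\m\leq\frac{e^{-Kt}}{\sqrt{k(t)}}\,\sP(F)
=\frac d{dt}\Big(e^{-Kt}\sqrt{k(t)}\Big)\,\sP(F).
\]
Integrating over $(0,\tau)$ and letting $\delta\to0$ gives \eqref{E:bobkov}.
\end{proof}

We now find a mountain pass critical point of $\cG_\eps$ on $\cL$.

\begin{proposition}\label{P:pass}
For small $\eps$ there is a $1$-Lipschitz function $z_\eps$ with $|z_\eps|\leq D$ and $\cG_\eps(z_\eps)\leq W+o(1)$, such that $f_\eps:=z_\eps\gamma_\eps(z_\eps)$ is nonzero and
\begin{equation}\label{E:kant}
\int f_\eps\,d\m=0,\qquad\int f_\eps w\,d\m\leq\int f_\eps z_\eps\,d\m\quad\text{for every $1$-Lipschitz }w .
\end{equation}
\end{proposition}

\begin{proof}
Take a sweepout with $\sup_s\cF(F_s)\leq W+\eps$. Its perimeters are bounded by $C$. By Proposition \ref{P:approx}, the functions $w_s:=z_{F_s}$ form a continuous path in $\cL$ from $D+1$ to $-D-1$, along which $\cG_\eps\leq W+o(1)$.

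Let $\Pi$ be the nearest point projection of $\sL^2(\X)$ onto $\cL$, let $\Lambda:=\sup|\Psi_\eps''|$, and consider the continuous map
\[
T:\cL\to\cL,\qquad Tz:=\Pi\big(z-\Lambda^{-1}\Psi_\eps'(z)\big).
\]
The variational inequality for $\Pi$ gives $\Lambda\|Tz-z\|_2^2\leq\int\Psi_\eps'(z)(z-Tz)\,d\m$. By Taylor's formula,
\begin{equation}\label{E:descent}
\cG_\eps(Tz)\leq\cG_\eps(z)-\tfrac\Lambda2\|Tz-z\|_2^2 .
\end{equation}
The disjoint open subsets $\cL^+:=\{\min z>0\}$ and $\cL^-:=\{\max z<0\}$ of $\cL$ are mapped into themselves by $T$. Indeed, if $b:=\min z>0$, then $y:=z-\Lambda^{-1}\Psi_\eps'(z)\geq b$ by \eqref{E:gauss}. The function $\max\{\Pi y,b\}\in\cL$ is then at least as close to $y$ as $\Pi y$, so $\Pi y\geq b$. The same argument applies to $\cL^-$.

Let $\cL^0:=\cL\setminus(\cL^+\cup\cL^-)$, a compact set. For each $n$, the path $s\mapsto T^nw_s$ joins $\cL^+$ to $\cL^-$, so $T^nw_s\in\cL^0$ for some $s$. By invariance, $T^jw_s\in\cL^0$ for all $j\leq n$. Since $\cG_\eps\geq-H$, inequality \eqref{E:descent} shows that one of these functions satisfies $\|Tz-z\|_2^2\leq C/(\Lambda n)$. Letting $n\to\infty$, we find a fixed point $z_\eps\in\cL^0$ of $T$ with $\cG_\eps(z_\eps)\leq W+o(1)$.

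Since $\X$ is connected, $z_\eps$ vanishes somewhere, and so $|z_\eps|\leq D$. It does not vanish identically, because $\Psi_\eps(0)\to+\infty$. By \eqref{E:gauss}, the fixed point equation says that $\int f_\eps(w-z_\eps)\,d\m\leq0$ for all $w\in\cL$. If $w$ is any $1$-Lipschitz function, then $z_\eps+a(w-z_\eps)\in\cL$ for small $a>0$, so the inequality holds for $w$ too. The choices $w=z_\eps\pm1$ give $\int f_\eps\,d\m=0$.
\end{proof}

By \eqref{E:kant}, Theorem \ref{T:needles} applies to $z_\eps$. The next lemma describes the resulting densities. Let $\mathcal D$ be the set of functions $\hat h:\R\to[0,\infty)$ which vanish outside $[-D,D]$ and such that $\hat h(t)e^{-Ht+\kappa t^2/2}$ is at most $1$, non-decreasing for $t<0$ and non-increasing for $t>0$. Integrating by parts, for $\hat h\in\mathcal D$ and every Lipschitz $\zeta:\R\to[0,\infty)$ we have
\begin{equation}\label{E:parts}
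\mp\int_{\{\pm t>0\}}\zeta'\,\hat h\,dt\leq\zeta(0)+\int_{\{\pm t>0\}}(\pm H-\kappa|t|)\,\zeta\,\hat h\,dt .
\end{equation}

\begin{lemma}\label{L:1D}
Let $h$ be a $\mathsf{CD}(K,N)$ density on a subinterval of $[-D,D]$ with
\[
\int\gamma_\eps h\,dt=1\qquad\text{and}\qquad\int t\,\gamma_\eps h\,dt=0 .
\]
Then $\|h-\hat h\|_{\sL^1(\R)}\leq o(1)$ for some $\hat h\in\mathcal D$.
\end{lemma}

\begin{proof}
Let $\eps_j\to0$ and let $h_j$ satisfy the assumptions for $\eps_j$. It is enough to show that a subsequence converges in $\sL^1$ to an element of $\mathcal D$. Put $b:=|K|$, so that $u_j(t):=h_j(t)e^{-bt^2/2}$ is log-concave, and set
\[
g_j(s):=\int\gamma_{\eps_j}(t-s)\,h_j(t)\,dt,\qquad\theta_j(s):=g_j(s)\,e^{-Hs-bs^2}.
\]
When $2b\eps_j^2\leq1$, the quadratic form $\eps_j^{-2}(t-s)^2-bt^2+2bs^2$ is non-negative. Then $\theta_j$ is a marginal of a log-concave function of $(t,s)$, and it is log-concave by Pr\'ekopa's theorem \cite{Pre}. The assumptions and \eqref{E:gauss} give $g_j(0)=1$ and $g_j'(0)=H$, that is, $\theta_j(0)=1$ and $\theta_j'(0)=0$. Hence $\theta_j\leq1$, and $\theta_j$ is non-decreasing for $s<0$ and non-increasing for $s>0$. Along a subsequence, $\theta_j$ converges pointwise to a function $\theta$ with the same properties. Thus $g_j\to\hat h:=\theta e^{Hs+bs^2}$ in $\sL^1_{loc}(\R)$.

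For large $j$ we have $\int h_j\leq2\int_{-D-1}^{D+1}g_j\leq C$. Since $g_j$ is a mollification of $h_j$ at a vanishing scale, it follows that $h_j\,dt\rightharpoonup\hat h\,dt$. In particular $\hat h$ vanishes outside $[-D,D]$ and $\int h_j\to\int\hat h$. Each $u_j$ is monotone on either side of some point $t_j\in[-D,D]$, and we may assume that $t_j$ converges. Weak convergence of monotone functions implies convergence almost everywhere. Therefore $h_j\to\hat h$ a.e., and in $\sL^1$ by Scheff\'e's lemma.

It remains to check that $\hat h\in\mathcal D$. Let $J$ be the interior of the interval $\{\hat h>0\}$; if $J$ is empty there is nothing to prove. On compact subsets of $J$ the concave functions $\log u_j$ converge uniformly, and their derivatives converge boundedly almost everywhere. So $\hat h$ satisfies \eqref{E:CD} on $J$. The set $J\cap(0,\infty)$ is either empty or of the form $(0,a)$. On it, $y:=(\log\hat h)'$ satisfies $y\leq H+2bt$, because $\theta$ is non-increasing.

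Let $w:=y-H+\kappa t$. This function has locally bounded variation, the singular part of its derivative is non-positive, and $\limsup_{t\downarrow0}w\leq0$. Where $0\leq w\leq\kappa D$ we have $|y-H|\leq\kappa D$, so $w'\leq0$ a.e.\ on this set by \eqref{E:CD} and \eqref{E:kappa}. Take a smooth non-decreasing function $\beta$ which vanishes exactly on $(-\infty,0]$ and is constant on $[\kappa D,\infty)$. By the chain rule, $\beta(w)$ is non-increasing, and it tends to $0$ as $t\downarrow0$. Hence $w\leq0$. This says that $\hat he^{-Ht+\kappa t^2/2}$ is non-increasing for $t>0$, and there it is bounded by $\theta(0+)\leq1$. The half-line $t<0$ is treated by replacing $(t,H)$ with $(-t,-H)$, which preserves \eqref{E:kappa}.
\end{proof}

\begin{thm}\label{T:pair}
Every $\X\in\cM$ admits a critical pair.
\end{thm}

\begin{proof}
Let $z_\eps$ be given by Proposition \ref{P:pass} and set $\mu_\eps:=\gamma_\eps(z_\eps)\m$. Then
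\[
\mu_\eps(\X)\leq W+H+o(1),\qquad\m(\{z_\eps=0\})\leq\mu_\eps(\X)/\gamma_\eps(0)\leq o(1).
\]
Along a sequence $\eps\to0$ we have $z_\eps\to z$ uniformly and $\mu_\eps\rightharpoonup\mu$. The measure $\mu$ is concentrated on $\Sigma:=\{z=0\}$, since $\gamma_\eps\to0$ uniformly away from the origin. In particular, $\int|z_\eps|\,d\mu_\eps\to0$.

Apply Theorem \ref{T:needles} to $f_\eps$ and $z_\eps$. Outside $\mathcal T$ we have $z_\eps=0$ almost everywhere. For a.e.\ $q$ we have $J_q\subset[-D,D]$ and $\int t\gamma_\eps h_q\,dt=0$, so $0\in J_q$. Set $m_q:=\int\gamma_\eps h_q\,dt$, and note that $\int m_q\,d\mathfrak q\leq\mu_\eps(\X)$. By Lemma \ref{L:1D}, $h_q/m_q$ lies within $\sL^1$-distance $o(1)$ of $\mathcal D$.

\emph{Proof of (a).} Since $0\in J_q$, the identity $|z_\eps|=\sd(\cdot,\{z_\eps=0\})$ holds almost everywhere, hence everywhere. By compactness it passes to the limit. Elements of $\mathcal D$ are bounded by $e^{HD}$, so
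\[
\m(\{a<z_\eps<b\})\leq\mu_\eps(\X)\big(e^{HD}(b-a)+o(1)\big)+\m(\{z_\eps=0\}).
\]
Fatou's lemma gives the second part of (a). In particular, $\m(\Sigma)=0$.

\emph{Proof of (b).} Let $\psi\geq0$ be Lipschitz, and let $C_\psi$ denote constants which also depend on $\psi$. We use \eqref{E:parts} with $\zeta:=\psi\circ\sigma_q$, extended to $\R$ by constants. Since $m_q\zeta(0)\leq\int(\zeta+C_\psi|t|)\gamma_\eps h_q\,dt$, we obtain
\[
\mp\int_{\{\pm t>0\}}\zeta'h_q\,dt\leq\int\big(\zeta+C_\psi|t|+C_\psi o(1)\big)\gamma_\eps h_q\,dt+\int_{\{\pm t>0\}}(\pm H-\kappa|t|)\,\zeta h_q\,dt .
\]
Integrating in $q$ and using \eqref{E:der},
\[
-\int\nabla\psi\cdot\nabla z_\eps^\pm\,d\m\leq\int\big(\psi+C_\psi|z_\eps|+C_\psi o(1)\big)\,d\mu_\eps+\int_{\{z_\eps^\pm>0\}}(\pm H-\kappa z_\eps^\pm)\,\psi\,d\m .
\]
The functions $z_\eps^\pm$ converge to $z^\pm$ weakly in $\mathsf W^{1,2}(\X)$, and $1_{\{z_\eps^\pm>0\}}\to1_{\{z^\pm>0\}}$ outside $\Sigma$. Letting $\eps\to0$ gives (b).

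\emph{Proof of (c).} Outside $\Sigma$ we have $\int_{z_\eps}^\infty\gamma_\eps\,ds\to1_{\{z<0\}}$. Therefore $\cG_\eps(z_\eps)$ converges to $\mu(\X)-H\m(\{z<0\})$, and this limit is at most $W$.
\end{proof}

\section{Local minimality of critical pairs}\label{S:min}

Here we prove Theorems \ref{T1} and \ref{T2}. Fix a critical pair $(z,\mu)$. Given a function or a constant $f$, we write
\[
E_f:=\{z<f\},\qquad E:=E_0,\qquad L:=\mu(\X)-H\m(E)\leq W .
\]
At this stage $E$ could be empty, and $\mu$ could be larger than the perimeter measure of $E$. By (a), $\m(\Sigma)=0$ and $\lip(z)=1$ outside $\Sigma$, so $|\nabla z|=1$ almost everywhere. By (b) and the Riesz theorem, there is a finite measure $\nu\geq\kappa z^+\m$ such that
\begin{equation}\label{E:nu}
\int\psi\,d\nu=\int\psi\,d\mu+\int_{\{z>0\}}(H\psi+\nabla\psi\cdot\nabla z)\,d\m\qquad\text{for all }\psi\in\Lip(\X).
\end{equation}

We will only write the estimates on the side $\{z>0\}$. Those on the other side follow by \emph{reversal}, that is, by replacing $(z,H)$ with $(-z,-H)$ and each set with its complement. Reversal preserves $\mu$, property (b), and property (a) with the same constant, and it adds the same number $H$ to $\cF$, $L$ and $W$. The estimates to which we apply it do not use the sign of $H$.

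The first lemma is our substitute for the second variation formula. The measure $\lambda_f$ in its statement should be thought of as the flux of $\nabla z$ through $\{z=f\}$.

\begin{lemma}\label{L:flux}
Let $f\geq0$ be Lipschitz, and let $\ell$ be an upper semicontinuous function with $\lip(f)\leq\ell\leq1/2$. Then $\m(\{z=f\})=0$, and there is a finite non-negative measure $\lambda_f$ such that $\sP(E_f,\cdot)\leq(1+2\ell^2)\lambda_f$ and
\begin{equation}\label{E:flux}
\int\chi\,d\lambda_f=\int\chi\,d\mu-\int_{\{z\leq f\}}\chi\,d\nu+\int_{\{0<z<f\}}(H\chi+\nabla\chi\cdot\nabla z)\,d\m
\end{equation}
for all $\chi\in\Lip(\X)$. If $f$ vanishes on an open set $U$, possibly empty, then
\begin{equation}\label{E:second}
\sP(E_f,\X\setminus U)-H\m(E_f)\leq L-\mu(U)-\nu(\{z\leq f\}\setminus U)+2\int\ell^2\,d\lambda_f .
\end{equation}
\end{lemma}

\begin{proof}
Almost everywhere, $p:=\nabla(z-f)\cdot\nabla z\geq1/2$. A gradient vanishes a.e.\ on each level set, so $\m(\{z=f\})=0$. Moreover,
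\[
|\nabla(z-f)|^2=p^2+|\nabla f|^2-(\nabla f\cdot\nabla z)^2\leq p^2(1+4\ell^2).
\]
For $\delta>0$ let $\psi_\delta:=\min\{1,(1-(z-f)/\delta)^+\}$. These functions equal $1$ on $\{z\leq0\}$ and converge pointwise to $1_{\{z\leq f\}}$ as $\delta\to0$. Setting $j_\delta:=-\nabla\psi_\delta\cdot\nabla z\geq0$, we have $|\nabla\psi_\delta|\leq(1+2\ell^2)j_\delta$. Formula \eqref{E:nu} with $\psi=\chi\psi_\delta$ reads
\[
\int\chi j_\delta\,d\m=\int\chi\,d\mu-\int\chi\psi_\delta\,d\nu+\int_{\{z>0\}}\psi_\delta\,(H\chi+\nabla\chi\cdot\nabla z)\,d\m .
\]
Hence $j_\delta\m$ converges weakly to a measure $\lambda_f\geq0$ satisfying \eqref{E:flux}. For every open set $A$, the upper semicontinuity of $\ell$ gives
\[
\sP(E_f,A)\leq\liminf_{\delta\to0}\int_A|\nabla\psi_\delta|\,d\m\leq\int_{\bar A}(1+2\ell^2)\,d\lambda_f .
\]
Exhausting open sets from inside and using outer regularity, we get $\sP(E_f,\cdot)\leq(1+2\ell^2)\lambda_f$.

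Finally, we apply \eqref{E:flux} to $\chi\equiv1$ and to functions supported in $U$. Since $U$ does not meet $\{0<z<f\}$, we find
\[
\lambda_f(\X)=L-\nu(\{z\leq f\})+H\m(E_f),\qquad\lambda_f(U)=\mu(U)-\nu(\{z\leq f\}\cap U).
\]
Subtracting these identities gives \eqref{E:second}.
\end{proof}

Since $\m(\{z=f\})=0$, the set $E_f$ varies continuously in $\sL^1$ when $f$ varies uniformly among the functions allowed in the lemma. The next upper density bound would classically come from the monotonicity formula. Here it comes from the definition of the width.

\begin{lemma}\label{L:density}
We have $L=W$ and $c\leq\mu(\X)\leq C$. For all $x\in\X$, $0<r\leq1$ and $f$ as in Lemma \ref{L:flux},
\[
\mu(B_r(x))\leq Cr^2\qquad\text{and}\qquad\lambda_f(B_r(x))\leq Cr^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{E:second} with $f\equiv t$, $\ell=0$ and $U=\emptyset$, we have $\cF(E_t)\leq L$ for $t\geq0$. By reversal the same holds for $t\leq0$. The sets $E_t$ with $|t|\leq D+1$ form a sweepout, so $W\leq L$. Thus $L=W$ and $\mu(\X)=W+H\m(E)$, which lies between $c$ and $C$ by Lemma \ref{L:basic}.

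We omit the center $x$ from the notation. Let $\chi:\X\to[0,1]$ be $1/r$-Lipschitz, with $\chi=0$ on $B_r$ and $\chi=1$ outside $B_{2r}$. For $t\geq0$, Lemma \ref{L:flux} and \eqref{E:vol} give
\begin{align*}
\sP(E_t,\X\setminus B_{2r})-H\m(E_t)&\leq\int\chi\,d\lambda_t-H\m(E_t)\\
&\leq W-\mu(B_r)+(|H|+r^{-1})\,\m(B_{2r})\leq W-\mu(B_r)+Cr^2 .
\end{align*}
By reversal, the resulting inequality holds for all $t\in\R$. Since $\sP(E_t\setminus B_{3r})\leq\sP(E_t,\X\setminus B_{2r})+\sP(B_{3r})$, we deduce
\[
\cF(E_t\setminus B_{3r})\leq W-\mu(B_r)+Cr^2\qquad\text{for all }t\in\R .
\]
These sets form a path from $\emptyset$ to $\X\setminus B_{3r}$. We complete it to a sweepout with the sets $\X\setminus B_s$, $0\leq s\leq3r$, which satisfy $\cF\leq Cr^2$. Hence
\[
W\leq\max\{W-\mu(B_r)+Cr^2,\ Cr^2\}.
\]
As $W\geq c$, this proves $\mu(B_r)\leq Cr^2$ for all $r$ below a fixed threshold. For larger $r$ it follows from $\mu(\X)\leq C$. Finally, \eqref{E:flux} applied to $1-\chi$ gives $\lambda_f(B_r)\leq\mu(B_{2r})+(|H|+r^{-1})\m(B_{2r})\leq Cr^2$.
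\end{proof}

The following lemma says that $\Sigma$ is strictly unstable, even after a small ball is discarded.

\begin{lemma}\label{L:gain}
There are $c_1,R_0>0$, depending only on $K,N,D,V,H$, such that
\[
\nu\big(\{z\leq t\}\setminus B_R(x)\big)\geq c_1t^2\qquad\text{for all }x\in\X\text{ and }0<t\leq R\leq R_0 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{L:density} we can choose $c_0>0$ and $R_0\leq1/(1+|H|)$ such that $\mu(\X\setminus B_{2R}(x))\geq c_0$ whenever $R\leq R_0$. Let $\chi:\X\to[0,1]$ be $1/R$-Lipschitz, with $\chi=0$ on $B_R(x)$ and $\chi=1$ outside $B_{2R}(x)$. Put $S:=\{0<z<t\}\setminus B_R(x)$. Formula \eqref{E:nu} with $\psi=\chi\,(1-z^+/t)^+$ gives
\[
\nu\big(\{z\leq t\}\setminus B_R(x)\big)\geq c_0-\big(|H|+R^{-1}+t^{-1}\big)\m(S)\geq c_0-3\,\m(S)/t .
\]
If $\m(S)\leq c_0t/6$, the right hand side is at least $c_0/2\geq c_0t^2/2$. Otherwise we use (a) to choose $c$ with $\m(\{0<z<ct\})\leq c_0t/12$. Then $z\geq ct$ on a subset of $S$ of measure at least $c_0t/12$, and
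\[
\nu(S)\geq\kappa\int_Sz\,d\m\geq\kappa\,c\,c_0\,t^2/12 .\qedhere
\]
\end{proof}

We come to the main step. If $E$ could be improved in a small ball, we would keep the improvement fixed while pushing the rest of $\Sigma$ to either side. After a definite time the area gained is enough to undo the improvement, and we obtain a sweepout which stays below the width.

\begin{proposition}\label{P:min}
There is $\rho=\rho(K,N,D,V,H)>0$ with the following property. If $U=B_\rho(x)$ and $F$ is a set of finite perimeter with $E\Delta F\subset\subset U$, then
\[
\mu(U)-H\m(E)\leq\sP(F,U)-H\m(F).
\]
\end{proposition}

\begin{proof}
Let $R\leq\min\{R_0,1/e\}$, write $\sd_x:=\sd(x,\cdot)$, and consider the logarithmic cutoff
\[
\eta:=\min\Big\{1,\frac{(\log(\sd_x/R^2))^+}{|\log R|}\Big\},\qquad
\ell_0:=\frac{1_{\{R^2\leq\sd_x\leq R\}}}{\sd_x\,|\log R|}.
\]
Then $\eta=0$ on $B_{R^2}(x)$ and $\eta=1$ outside $B_R(x)$. The function $\ell_0$ is upper semicontinuous and $\lip(\eta)\leq\ell_0$. Set $t_0:=R^2/2$. For $0\leq t\leq t_0$ and $s\geq0$, Lemma \ref{L:flux} applies to $f=t\eta+s$ with $\ell=t\ell_0$. Summing the bound of Lemma \ref{L:density} over at most $C|\log R|$ dyadic annuli, we obtain
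\[
2\int\ell_0^2\,d\lambda_f\leq\frac C{|\log R|}.
\]
We fix $R$, depending only on $K,N,D,V,H$, so that the right hand side is at most $c_1/2$. We then fix $\rho\leq R^2$ so that the error $C\rho^2$ in Lemma \ref{L:basic}(2) is at most $c_1t_0^2/4$. Since $f\geq t$ outside $B_R(x)$, Lemma \ref{L:gain} yields
\begin{equation}\label{E:net}
-\nu(\{z\leq f\}\setminus U)+2\int\ell^2\,d\lambda_f\leq-c_1t^2/2 .
\end{equation}

Suppose by contradiction that
\[
\delta:=\mu(U)-\sP(F,U)+H\big(\m(F)-\m(E)\big)>0 .
\]
We join $F$ to $\X$ by three consecutive paths.

\emph{First path.} For $0\leq t\leq t_0$ let $F_t:=F\cup(E_{t\eta}\setminus E)$. Then $F_0=F$. The set $F_t$ agrees with $F$ in $U$, and with $E_{t\eta}$ outside a compact subset of $U$. Therefore
\[
\cF(F_t)=\sP(F,U)+\sP(E_{t\eta},\X\setminus U)-H\m(E_{t\eta})-H\big(\m(F)-\m(E)\big).
\]
By \eqref{E:second} and \eqref{E:net}, $\cF(F_t)\leq W-\delta-c_1t^2/2$.

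\emph{Second path.} By \eqref{E:second} with the empty open set, and by \eqref{E:net},
\begin{equation}\label{E:low}
\cF(E_{t_0\eta+s})\leq W-c_1t_0^2/2\qquad\text{for all }s\geq0 .
\end{equation}
The sets $F_{t_0}$ and $E_{t_0\eta}$ differ only in $U$, and both satisfy $\cF\leq W-c_1t_0^2/2$. By Lemma \ref{L:basic}(2) they are joined by a path along which $\cF\leq W-c_1t_0^2/4$.

\emph{Third path.} The sets $E_{t_0\eta+s}$, $0\leq s\leq D+1$, join $E_{t_0\eta}$ to $\X$ and satisfy \eqref{E:low}.

Altogether, $F$ is joined to $\X$ by a path along which $\cF\leq W-\min\{\delta,c_1t_0^2/4\}$. The number $\delta$ is unchanged by reversal, so $F$ is also joined to $\emptyset$ by a path with the same bound. The two paths form a sweepout, and this contradicts the definition of $W$.
\end{proof}

We can now restate and prove the first two theorems of the Introduction.

\begin{customthm}{2}
Assume \eqref{E:curv}. There is $\rho=\rho(K,N,D,V,H)>0$ such that every $\X\in\cM$ contains an open set $E$ with the following properties.
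\begin{enumerate}
\item[(i)] $\cF(E)=W_H(\X)>0$.
\item[(ii)] $\cF(E)\leq\cF(F)$ whenever $E\Delta F\subset\subset B_\rho(x)$ for some $x\in\X$.
\item[(iii)] $\sP(E,B_r(x))\geq \m(B_{r/3}(x))/(4r)$ for all $x\in\partial E$ and $0<r\leq\rho$.
\end{enumerate}
\end{customthm}

\begin{proof}
Let $(z,\mu)$ be a critical pair, given by Theorem \ref{T:pair}, and let $E:=\{z<0\}$. Take $\rho$ as in Proposition \ref{P:min}, and small enough that $H\rho\leq1/2$. Lemma \ref{L:flux} with $f\equiv0$ gives $\sP(E,\cdot)\leq\lambda_0\leq\mu$. Proposition \ref{P:min} with $F=E$ gives $\mu(U)\leq\sP(E,U)$ for every ball $U$ of radius $\rho$. Hence
\[
\mu=\sP(E,\cdot).
\]
Now (i) follows from Lemmas \ref{L:density} and \ref{L:basic}, and (ii) follows from Proposition \ref{P:min}.

For (iii), let $x\in\Sigma\supset\partial E$ and $\psi:=(r-2|z|-\sd_x)^+$. The set $\{\psi>0\}$ contains $B_{r/3}(x)$ and is contained in $B_r(x)$. Almost everywhere on it, $-\nabla\psi\cdot\nabla|z|=2+\nabla\sd_x\cdot\nabla|z|\geq1$. Adding the two inequalities in (b), we get
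\[
\m(\{\psi>0\})\leq2r\,\mu(B_r(x))+Hr\,\m(\{\psi>0\}).
\]
Since $Hr\leq1/2$, this proves (iii). It also shows that $\Sigma$ is the support of $\sP(E,\cdot)$, so that $\Sigma=\partial E$.
\end{proof}

\begin{customthm}{1}
Let $(\X,\sd,\aH^N)$ be an $\RCD(K,N)$ space with $K>0$, $N\geq3$ and $\aH^N(\X)\geq v>0$. Then there is an open set $E\subset\X$ with $\sP(E)=W_0(\X)>0$ which is perimeter minimizing in every ball of radius $\rho=\rho(K,N,v)>0$. If $\X$ has no boundary, then $\partial E$ is a topological $(N-1)$-manifold outside a closed set of Hausdorff dimension at most $N-3$.
\end{customthm}

\begin{proof}
The diameter of $\X$ is at most $D:=\pi\sqrt{(N-1)/K}$ by \cite{Sturm}, and $\aH^N(B_r(x))\leq\omega_Nr^N$ by the Bishop inequality \cite{DPG}. So the normalized measure satisfies \eqref{E:vol} with $V=\omega_ND^{N-3}/v$. Normalizing multiplies all perimeters by the same factor, and the first assertion is Theorem \ref{T2} with $H=0$.

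By (iii), $\partial E$ is the support of the perimeter measure. The regularity theorem of Mondino and Semola (see \cite[Section 1.2]{MS}) states the following. If a set is perimeter minimizing in a ball $B_{2r}(x)$ of a non-collapsed $\RCD(K,N)$ space, and this ball does not meet the boundary of the space, then in $B_r(x)$ the boundary of the set is bi-H\"older homeomorphic to an $(N-1)$-manifold, outside a relatively closed set of dimension at most $N-3$. We apply it to finitely many balls of radius $r=\rho/2$ covering $\partial E$.
\end{proof}

\section{Convergence of min-max hypersurfaces in \texorpdfstring{$\RCD(K,N)$}{RCD(K,N)}}\label{S:conv}

To prove Theorem \ref{T3} we need to turn fine chains of sets into paths, uniformly over $\cM$. Interpolation results of this type are classical in min-max theory \cite{Pitts}. The device of passing through a constrained minimizer is borrowed from \cite{CL,CLS}.

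\begin{lemma}\label{L:interp}
For every $\alpha>0$ there is $\delta>0$ such that the following holds in every $\X\in\cM$. If $E,F$ have finite perimeter and $\m(E\Delta F)<\delta$, then they are joined by a path along which $\cF\leq\max\{\cF(E),\cF(F)\}+\alpha$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the class of sets of finite perimeter which contain $E\cap F$ and are contained in $E\cup F$. Let $G$ minimize $\cF$ in $\mathcal C$. By symmetry it suffices to join $E$ to $G$.

Fix $r\leq1/2$, $x\in\X$ and $E'\in\mathcal C$. Let $\chi:\X\to[0,1]$ be $1/r$-Lipschitz, with $\chi=1$ on $B_r(x)$ and $\chi=0$ outside $B_{2r}(x)$. When \eqref{E:cut} is applied to two sets of $\mathcal C$, almost all the level sets belong to $\mathcal C$. Applying it to the pair $(G,E')$ and using the minimality of $G$, we get
\[
\int\chi\,d(\cF_G-\cF_{E'})\leq\delta/r .
\]
Applying it to the pair $(E',G)$, we then find a level set $E''\in\mathcal C$ with $\cF(E'')\leq\cF(E')+2\delta/r$. The set $E''$ agrees with $E'$ outside $B_{2r}(x)$. It agrees with $G$ on $B_r(x)$, and also wherever $E'$ does.

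The space $\X$ is covered by $n=n(r,K,N,D)$ balls of radius $r$. Starting from $E$ and repeating this step in each of them, we reach $G$. By Lemma \ref{L:basic}(2), we obtain a path from $E$ to $G$ along which $\cF\leq\cF(E)+2n\delta/r+Cr^2$. We conclude by choosing first $r$ and then $\delta$.
\end{proof}

\begin{customthm}{3}
Assume \eqref{E:curv}, and let $\X_i\in\cM$ converge to $\X$ in the measured Gromov--Hausdorff sense. Then $W_H(\X_i)\to W_H(\X)$. Along a subsequence, the sets $E_i\subset\X_i$ constructed in Theorem \ref{T2} converge in $\sL^1$ to an open set $E\subset\X$ satisfying (i)--(iii), the perimeter measures converge weakly, and $\partial E_i\to\partial E$ in the Hausdorff sense.
\end{customthm}

\begin{proof}
We may pass to subsequences freely, and assume that $W_H(\X_i)$ converges to some $W_\infty$. Let $(z_i,\mu_i)$ be critical pairs with $E_i=\{z_i<0\}$ and $\mu_i=\sP(E_i,\cdot)$. Fix $\alpha>0$ and let $\delta$ be given by Lemma \ref{L:interp}.

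\emph{Convergence of the widths.} From a sweepout of $\X$ with $\cF\leq W+\alpha$ we select sets $\emptyset=F^0,\dots,F^n=\X$ with $\m(F^j\Delta F^{j+1})<\delta$. We approximate them by sets in $\X_i$ as in Proposition \ref{P:ABS}(2), keeping $\emptyset$ and $\X_i$ as endpoints. For large $i$, Lemma \ref{L:interp} joins consecutive sets. This gives $W_\infty\leq W+2\alpha$.

Conversely, by Definition \ref{D:pair}(a) there is a partition $t_0<\dots<t_n$ of $[-D-1,D+1]$, independent of $i$, such that consecutive sets $\{z_i<t_j\}$ differ by measure at most $\delta/2$. These sets satisfy $\cF\leq W_H(\X_i)$, as we saw in Lemma \ref{L:density}. By Proposition \ref{P:ABS} they subconverge to a chain from $\emptyset$ to $\X$, with $\cF\leq W_\infty$ and with steps of measure at most $\delta/2$. Lemma \ref{L:interp} gives $W\leq W_\infty+\alpha$. Since $\alpha$ is arbitrary, $W_\infty=W$.

\emph{Convergence of the sets.} Extend $z_i$ to $1$-Lipschitz functions on $Z$. We may assume that $z_i\to z$ uniformly and $\mu_i\rightharpoonup\mu$. By Definition \ref{D:pair}(a), the sets $\partial E_i=\X_i\cap\{z_i=0\}$ converge in the Hausdorff sense to $\Sigma:=\X\cap\{z=0\}$, and $\m(\Sigma)=0$. Hence $E_i\to E:=\X\cap\{z<0\}$ in $\sL^1$, and $\sP(E,\cdot)\leq\mu$ by lower semicontinuity.

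Let $F$ have finite perimeter, with $E\Delta F\subset\subset B_s(x)$ for some $s<\rho$, and let $F_i\to F$ be as in Proposition \ref{P:ABS}(2). Take a Lipschitz function $\chi:Z\to[0,1]$ which equals $1$ on $B_s(x)$ and has compact support in $B_\rho(x)$. For large $i$, the level sets of $(1-\chi)1_{E_i}+\chi1_{F_i}$ are competitors for $E_i$ in (ii). By \eqref{E:cut},
\[
\int\chi\,d(\cF_{E_i}-\cF_{F_i})\leq\int_{E_i\Delta F_i}|\nabla\chi|\,d\m_i .
\]
The right hand side tends to zero, because $\m_i((E_i\Delta F_i)\setminus B_s(x))\to0$. For $F=E$ we obtain $\int\chi\,d\mu\leq\int\chi\,d\sP(E,\cdot)$. As $x$ is arbitrary, $\mu=\sP(E,\cdot)$, and (i) follows. For general $F$ we then obtain $\int\chi\,d(\cF_E-\cF_F)\leq0$. This is (ii), since $\cF_E-\cF_F$ is concentrated on $\{\chi=1\}$. Finally, the bound (iii) passes to the limit at every point of $\Sigma$. So $\Sigma$ is the support of $\sP(E,\cdot)$, and $\Sigma=\partial E$.
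\end{proof}

\appendix
\section{Appendix}

We record what the theorems give for manifolds, Ricci limits and Alexandrov spaces, and we show that dimension two must be excluded.

\begin{corollary}
Let $\M$ be a closed connected Riemannian manifold of dimension $n\geq3$ with $\Ric\geq K$. For every $H\geq0$ with $H^2>-(n-1)K$ there is an open set in $\M$ whose boundary is nonempty and, outside a closed set of dimension at most $n-8$, is a smooth embedded hypersurface of constant mean curvature $H$. The set minimizes $\cF$ in all balls of a radius depending only on $n$, $K$, $H$, an upper bound on the diameter and a lower bound on the volume.
\end{corollary}

\begin{proof}
By the Bishop inequality, Theorem \ref{T2} applies with $N=n$. A set satisfying (ii) minimizes the perimeter under a volume constraint in small balls. Its boundary therefore has the stated regularity \cite{Mor}, and the first variation shows that the mean curvature is $H$.
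\end{proof}

\begin{corollary}
Let $\M_i$ be closed connected manifolds of dimension $n\geq3$, with $\Ric\geq K>0$ and volume at least $v>0$, converging in the Gromov--Hausdorff sense to $\X$. Then $W_0(\M_i)\to W_0(\X)$, the widths being computed with $\aH^n$. Moreover, there are closed minimal hypersurfaces in $\M_i$ realizing the width which subconverge, in the Hausdorff sense and in area, to a locally perimeter minimizing boundary in $\X$.
\end{corollary}

\begin{proof}
Under these assumptions the measures $\aH^n$ converge as well \cite[Theorem 1.2]{DPG}, so Theorem \ref{T3} applies with $H=0$.
\end{proof}

An $n$-dimensional Alexandrov space of curvature at least $k$ is a non-collapsed $\RCD((n-1)k,n)$ space \cite{Pet,ZhZh}. Hence, for $n\geq3$, the boundary of any convex body in $\mathbb S^{n+1}$ contains a closed minimal hypersurface. Likewise, the boundary of any convex body in $\R^{n+1}$ contains a closed hypersurface of constant mean curvature $H$, in the sense of Theorem \ref{T2}, for every $H>0$.

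\begin{example}\label{E:dim2}
Let $\X$ be the double of an equilateral triangle of area less than $\pi/3$ in the unit sphere. It is an Alexandrov surface of curvature at least $1$, so $(\X,\sd,\aH^2)$ is an $\RCD(1,2)$ space. Its area is less than $2\pi/3$, and it has three conical points of angle $\vartheta\in(2\pi/3,\pi)$.

Suppose that $\X$ contains a locally perimeter minimizing set of positive perimeter. Its boundary avoids the conical points. Indeed, a blow-up at such a point would be bounded by at least two rays, and cutting a corner would shorten it. The boundary therefore contains a smooth simple closed geodesic. One of the two discs bounded by this geodesic contains at most one conical point. By the Gauss--Bonnet theorem, the area of this disc is $2\pi$ or $\vartheta$, which exceeds the area of $\X$. So Theorem \ref{T1} fails for $N=2$, and the exponent $3$ in \eqref{E:vol} cannot be replaced by $2$.
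\end{example}

\begin{thebibliography}{99}
\small
\bibitem{ABS} L. Ambrosio, E. Bru\`e, D. Semola, \emph{Rigidity of the 1-Bakry--\'Emery inequality and sets of finite perimeter in RCD spaces}, Geom. Funct. Anal. 29 (2019).
\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).
\bibitem{AHP} L. Ambrosio, S. Honda, J. Portegies, \emph{Continuity of nonlinear eigenvalues in $\mathsf{CD}(K,\infty)$ spaces with respect to measured Gromov--Hausdorff convergence}, Calc. Var. PDE 57 (2018).
\bibitem{BL} D. Bakry, M. Ledoux, \emph{L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator}, Invent. Math. 123 (1996).
\bibitem{Bel} C. Bellettini, \emph{Multiplicity-1 minmax minimal hypersurfaces in manifolds with positive Ricci curvature}, arXiv:2004.10112.
\bibitem{BMS} C. Bellettini, K. Marshall-Stevens, \emph{On isolated singularities and generic regularity of min-max CMC hypersurfaces}, arXiv:2307.10388.
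\bibitem{BWi} C. Bellettini, N. Wickramasekera, \emph{The inhomogeneous Allen--Cahn equation and the existence of prescribed-mean-curvature hypersurfaces}, arXiv:2010.05847.
\bibitem{BWo} C. Bellettini, M. Workman, \emph{Embeddedness of min-max CMC hypersurfaces in manifolds with positive Ricci curvature}, arXiv:2212.09605.
\bibitem{CM} F. Cavalletti, A. Mondino, \emph{Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds}, Invent. Math. 208 (2017).
\bibitem{CL} G. Chambers, Y. Liokumovich, \emph{Existence of minimal hypersurfaces in complete manifolds of finite volume}, Invent. Math. 219 (2020).
\bibitem{Ch} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).
\bibitem{CLS} O. Chodosh, Y. Liokumovich, L. Spolaor, \emph{Singular behavior and generic regularity of min-max minimal hypersurfaces}, arXiv:2007.11560.
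\bibitem{Cu} A. Cucinotta, \emph{Convergence of the area functional on spaces with lower Ricci bounds and applications}, arXiv:2405.11938.
\bibitem{DPG} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem{DPM} N. De Ponti, A. Mondino, \emph{Sharp Cheeger--Buser type inequalities in $\RCD(K,\infty)$ spaces}, J. Geom. Anal. 31 (2021), arXiv:1902.03835.
\bibitem{Dey} A. Dey, \emph{A comparison of the Almgren--Pitts and the Allen--Cahn min-max theory}, arXiv:2004.05120.
\bibitem{Ding} Q. Ding, \emph{Area-minimizing hypersurfaces in manifolds of Ricci curvature bounded below}, arXiv:2107.11074.
\bibitem{Gro} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.
\bibitem{Gru} P. Gruber, \emph{A typical convex surface contains no closed geodesic!}, J. Reine Angew. Math. 416 (1991).
\bibitem{Gua} M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018).
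\bibitem{KMN} D. Ketover, F. C. Marques, A. Neves, \emph{The catenoid estimate and its geometric applications}, J. Differential Geom. 115 (2020).
\bibitem{Kla} B. Klartag, \emph{Needle decompositions in Riemannian geometry}, Mem. Amer. Math. Soc. 249 (2017).
\bibitem{Mir} M. Miranda Jr., \emph{Functions of bounded variation on ``good'' metric spaces}, J. Math. Pures Appl. 82 (2003).
\bibitem{MS} A. Mondino, D. Semola, \emph{Weak Laplacian bounds and minimal boundaries in non-smooth spaces with Ricci curvature lower bounds}, Mem. Amer. Math. Soc., arXiv:2107.12344.
\bibitem{Mor} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003).
\bibitem{Pet} A. Petrunin, \emph{Alexandrov meets Lott--Villani--Sturm}, M\"unster J. Math. 4 (2011).
\bibitem{Pitts} J. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.
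\bibitem{Pog} A. V. Pogorelov, \emph{Quasi-geodesic lines on a convex surface}, Mat. Sbornik 25 (1949).
\bibitem{Pre} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973).
\bibitem{Raj} T. Rajala, \emph{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. PDE 44 (2012).
\bibitem{RL} A. Ram\'irez-Luna, \emph{Orientability of min-max hypersurfaces in manifolds of positive Ricci curvature}, arXiv:1907.12519.
\bibitem{Sav} G. Savar\'e, \emph{Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. 34 (2014).
\bibitem{SS} R. Schoen, L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).
\bibitem{Sturm} K.-T. Sturm, \emph{On the geometry of metric measure spaces II}, Acta Math. 196 (2006).
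\bibitem{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014).
\bibitem{ZhZh} H.-C. Zhang, X.-P. Zhu, \emph{Ricci curvature on Alexandrov spaces and rigidity theorems}, Comm. Anal. Geom. 18 (2010).
\bibitem{Zhou} X. Zhou, \emph{Min-max hypersurface in manifold of positive Ricci curvature}, arXiv:1504.00966.
\bibitem{ZZ} X. Zhou, J. Zhu, \emph{Min-max theory for constant mean curvature hypersurfaces}, Invent. Math. 218 (2019).
\end{thebibliography}

\end{document}
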